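# Chinburg's conjecture and the cone of two-variable Mahler measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Mahler measures of polynomials in $\mathbb Z[x,y]$ up to positive rational multiples: they are exactly the nonnegative rational combinations of regulator integrals on algebraic curves. This proves the strong Chinburg conjecture on $L'(\chi,-1)$ for every odd quadratic character $\chi$. Together with the Hecke-equivariant form of Beilinson's theorem, it proves the analogous statement for $L'(E,0)$ for every elliptic curve $E/\mathbb Q$.

## 1. Introduction

The Mahler measure $m(R)$ of a nonzero rational function $R(x,y)$ is the mean of $\log|R|$ over the torus $|x|=|y|=1$. Smyth [Sm] proved that $m(1+x+y)=L'(\chi_{-3},-1)$. In 1984 Chinburg asked whether, for every odd primitive quadratic character $\chi$, some $P\in\mathbb Z[x,y]$ has $m(P)\in\mathbb Q^\times L'(\chi,-1)$. This is the *strong Chinburg conjecture* [HMR, Conjecture A]. The *weak* conjecture allows $P\in\mathbb Q(x,y)$.

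### Previous results

According to Hokken, Mehrabdollahei and Ringeling [HMR], the strong conjecture was known for 18 conductors, through work of Smyth, Ray [Ra], Boyd and Rodriguez-Villegas [BRV], and Liu and Qin. The paper [HMR] gives numerical examples for eight more conductors, and proves the weak conjecture if cyclotomic coefficients are allowed.

Guo and Tao [GT] recently proved the weak conjecture, even with $P\in\mathbb Q[x,y]$. As they point out, this does not give the strong form, because clearing a denominator $N$ adds $\log N$ to the measure.

For elliptic curves, Boyd [Bo] found many numerical identities $m(P)=rL'(E,0)$. Some have been proved for particular curves; see for example [RV, RZ]. I know of no earlier result covering all elliptic curves.

### New results

**Theorem A.** *For every odd primitive quadratic character $\chi$ there are a nonzero $P\in\mathbb Z[x,y]$ and an integer $n\ge1$ with $m(P)=n\,L'(\chi,-1)$.*

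**Theorem B.** *For every elliptic curve $E/\mathbb Q$ there are a nonzero $P\in\mathbb Z[x,y]$ and an integer $n\neq0$ with $m(P)=n\,L'(E,0)$. The same holds with $L'(E,0)$ replaced by $\sum_\sigma\sigma(\alpha)L'(\mathbf f^\sigma,0)$, where $\mathbf f$ is any newform of weight 2, $\alpha$ lies in its coefficient field, and $\sigma$ runs over the embeddings of that field.*

Both follow from a description of all two-variable measures. Put
$$\mathcal M=\{r\,m(P): r\in\mathbb Q_{\ge0},\ 0\ne P\in\mathbb Z[x,y]\}\subset[0,\infty).$$
This set is closed under addition. Fix $\overline{\mathbb Q}\subset\mathbb C$, and write
$$\eta(f,g)=\log|g|\,d\arg f-\log|f|\,d\arg g .$$
Let $\mathcal R\subset\mathbb R$ be the $\mathbb Q$-span of all numbers $\frac1{2\pi}\int_\gamma\eta(f,g)$. Here $f,g$ are nonzero rational functions on a smooth projective curve $X/\overline{\mathbb Q}$, and $\gamma$ is a path in $X(\mathbb C)$ with algebraic endpoints that avoids their zeros and poles.

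**Theorem C.** *We have $\mathcal M=\mathcal R\cap[0,\infty)$.*

**Corollary D.** *Each of the following numbers has a positive integer multiple of the form $m(P)$ with $P\in\mathbb Z[x,y]$:*

1. *$|m(R)|$, for $R\in\overline{\mathbb Q}(x,y)^\times$;*
2. *$\log\alpha$, for real algebraic $\alpha>1$;*
3. *$\operatorname{vol}(M)/\pi$, for a complete hyperbolic 3-manifold $M$ of finite volume.*

The analogue in one variable is false. There $e^{m(P)}$ is an algebraic integer, so $\log(3/2)$ is not a rational multiple of a measure.

Our proof gives no bound for $n$ or $\deg P$. We do not treat Chinburg's further question on $L'(\chi,1-2k)$ in $2k$ variables for $k\ge2$.

### Method

Theorem B relies on the principle used by Brunault [Br]: an equivariant regulator formula, unlike a formula for a determinant, can be projected to each factor. For newforms, this writes the $L$-values above as linear combinations of regulator integrals; for Dirichlet characters, a classical identity does so. These combinations have coefficients of both signs, however, and Mahler measures of polynomials can only be added. Theorem C removes this obstruction.

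By Hahn–Banach, Theorem C reduces to showing that a $\mathbb Q$-linear functional which is nonnegative on $\mathcal M$ is a multiple of the identity. We construct polynomials whose integration path runs $N$ times along a given arc, while the normalized measure stays bounded as $N\to\infty$. This forces the functional to vary harmonically in pencils of functions, and Liouville's theorem finishes the proof.

The regulator formula for $m(P)$ is due to Deninger [De]. The device of dominating one function by a high power of another also appears in [GT].

**Notation.** Put $K=\mathbb Q(i)$ and $\Lambda=\{\log|\alpha|:\alpha\in\overline{\mathbb Q}^\times\}$. Then $\Lambda$ is a $\mathbb Q$-subspace of $\mathcal R$. Since $m(P\bar P)=2m(P)$, the set $\mathcal M$ contains the measures of nonzero polynomials over $\mathbb Z[i]$.

We say that $e\in\mathcal M$ *dominates* $\xi\in\mathbb R$ if $re\pm\xi\in\mathcal M$ for some $r\in\mathbb Q$ and both signs. The numbers dominated by $e$ form a $\mathbb Q$-vector space. The letters $C$ and $\kappa$ denote positive constants that may change from line to line.

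## 2. Regulator integrals

The form $\eta(f,g)$ is closed, bimultiplicative and antisymmetric. Its integral around a zero or pole is $\pm2\pi$ times the logarithm of the absolute value of the tame symbol.

Let $S$ be a finite set of algebraic points containing no zero or pole of $f$ or $g$. It follows that
$$\langle f,g\rangle_\gamma=\frac1{2\pi}\int_\gamma\eta(f,g)$$
depends, modulo $\Lambda$, only on the class of $\gamma$ in $H_1(X(\mathbb C),S)$. Identities between such brackets are understood modulo $\Lambda$. If $D$ is the Bloch–Wigner dilogarithm, then
$$\eta(z,1-z)=-dD(z).\tag{1}$$

For nonconstant functions $x,y$, let $\Delta(x,y)$ be the closure of $\{|x|=1,\ |y|>1\}$, oriented by increasing $\arg x$. It is a semialgebraic chain, and its boundary consists of algebraic points with $|x|=|y|=1$. Suppose that
$$P(T_1,T_2)=P^*(T_1)\prod_{x(t)=T_1}(T_2-y(t))$$
is a polynomial over $\overline{\mathbb Q}$. Jensen's formula gives
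$$m(P)=m(P^*)+\frac1{2\pi}\int_{|x|=1}\log^+|y|\,d\arg x=m(P^*)+\frac1{2\pi}\int_{\Delta(x,y)}\eta(x,y),\tag{2}$$
and $m(P^*)\in\Lambda$. The chain can be moved off the poles of $y$ without changing the integral, since a detour of radius $r$ contributes $O(r\log(1/r))$. Applying (2) to irreducible factors, we get
$$m(R)\in\mathcal R\quad\text{for all }R\in\overline{\mathbb Q}(x,y)^\times.\tag{3}$$

A *marked curve* is a smooth, projective, geometrically connected curve $X$ over a number field $k$, where $K\subset k\subset\mathbb C$, together with distinct points $p,q\in X(k)$. We view $X$ as a curve over $K$. Its complex points then form the compact Riemann surface
$$\mathcal X=\bigsqcup_\sigma X^\sigma(\mathbb C),$$
where $\sigma$ runs over the $K$-embeddings $k\to\mathbb C$. Let $S\subset\mathcal X$ consist of all $p^\sigma$ and $q^\sigma$.

An *arc system* $\gamma$ consists of one smooth simple arc between $p^\sigma$ and $q^\sigma$ in each component, with either orientation. Put
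$$U_n=\{f\in k(X)^\times: f-1\text{ vanishes to order at least }n\text{ at }p\text{ and }q\}.$$
Let $W_\gamma$ be the $\mathbb Q$-span of $\Lambda$ and all $\langle f,g\rangle_\gamma$ with $f,g\in U_1$. Define $W'_\gamma$ in the same way using $U_2$.

**Lemma 2.1.** *We have $W_\gamma=W'_\gamma$. Moreover $\mathcal R=\sum W_\gamma$, summed over all marked curves and arc systems.*

*Proof.* **Step 1.** We show that $\langle s,f\rangle_\gamma\in W'_\gamma$ if $f\in U_4$ and $s$ has no zero or pole at $p,q$.

Writing $s=(ns)/n$ for a suitable integer $n$, we may assume that $s(p),s(q)\ne1$. Write $f=1-se_1e_2$, where $e_1,e_2$ vanish to order at least 2 at $p,q$. Define elements of $U_2$ by
$$\alpha_j=\frac{1-e_j}{1-se_j},\qquad\beta_j=\frac1{1-se_j}.$$
Direct computation gives
$$1-s\alpha_j=(1-s)\beta_j,\qquad1-s\alpha_1\alpha_2=(1-s)\beta_1\beta_2f.$$
The four functions $z=s,\ s\alpha_1,\ s\alpha_2,\ s\alpha_1\alpha_2$ agree on $S$. By (1), the four brackets $\langle z,1-z\rangle_\gamma$ are equal. Summing them with signs $+,-,-,+$ gives
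$$0=\langle s,f\rangle_\gamma+\langle\alpha_1\alpha_2,\beta_1\beta_2f\rangle_\gamma-\langle\alpha_1,\beta_1\rangle_\gamma-\langle\alpha_2,\beta_2\rangle_\gamma ,$$
which proves the claim.

**Step 2.** Choose $\tau\in k(X)$ with a simple zero at $p$ and a simple pole at $q$. Let $f,g$ have no zero or pole at $p,q$. There are $r,s\in k(t)$ such that $f/r(\tau)$ and $g/s(\tau)$ lie in $U_4$. By Step 1,
$$\langle f,g\rangle_\gamma\equiv\langle r(\tau),s(\tau)\rangle_\gamma\pmod{W'_\gamma}.\tag{4}$$
On each component, $\tau\circ\gamma$ and $\tau^2\circ\gamma$ are paths in $\mathbb P^1$ with the same endpoints. So the right side of (4) equals $\langle r(\tau^2),s(\tau^2)\rangle_\gamma$. This lies in $W'_\gamma$ when $f,g\in U_1$. Hence $W_\gamma=W'_\gamma$.

**Step 3.** Put $W=\sum W_\gamma\subset\mathcal R$. Up to homotopy, every path in the definition of $\mathcal R$ is a concatenation of simple arcs with algebraic endpoints.

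Such an arc is half the sum of two arc systems: choose arcs in the other components and use both orientations. So Step 1 and (4) hold for single arcs, modulo $W$. It therefore suffices to show that $\langle r,s\rangle\in W$ for paths in $\mathbb P^1$ between distinct algebraic points.

By a Möbius transformation, take the endpoints to be $0$ and $\infty$. If $r=1$ at both endpoints, the substitution $t\mapsto t^4$ and Step 1 give $\langle r,s\rangle\in W$. Thus $\langle r,s\rangle\bmod W$ depends only on the endpoint values of $(r,s)$.

Let $\omega(z,w)\in\mathbb R/W$ be its value when $(r,s)$ goes from $(1,1)$ to $(z,w)$. Then $\omega$ is bimultiplicative and antisymmetric. Passing through a third point where $r=s=1$, we see that the value from $(z,w)$ to $(z',w')$ is $\omega(z',w')-\omega(z,w)$.

Taking $s$ constant now gives $\omega(z,w)=\frac1{2\pi}\arg z\,\log|w|$. Therefore
$$\omega(z,w)=\omega(z/|z|,|w|)=-\omega(|w|,z/|z|)=0.\qquad\square$$

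## 3. Logarithms of algebraic numbers

**Lemma 3.1.** *For each $n\ge1$ there are an integer $D_n\ge2$ and a number $\epsilon_n>0$ with the following property. Let $\theta>0$ be an algebraic integer of degree $d$, and let $q$ be a positive integer. Suppose that $|\theta/q-1|<\epsilon_n$, and that $|\theta'|<\epsilon_nq$ for the other conjugates $\theta'$ of $\theta$. Then*
$$d\log D_n+(2n+1)d\log q+\nu\log(q/\theta)\in\mathcal M\tag{5}$$
*for both $\nu=n^2$ and $\nu=-(n+1)^2$.*

*Proof.* For a large integer $R$, put
$$x(t)=t\prod_{j=1}^{2n}\bigl(1-t/R^{2j-1}\bigr)^{2(-1)^j}.$$
This function has degree $2n+1$ and a pole at infinity. For $0\le k\le2n$, we have $x(R^{2k}t)\to t^{(-1)^k}$ locally uniformly on $\mathbb C^\times$ as $R\to\infty$.

Fix $R$ large. Then $\Gamma=\{|x|=1\}$ consists of $2n+1$ Jordan curves $\Gamma_k$, close to the circles $|t|=R^{2k}$. On $\Gamma_k$, the value $|x(2t)|$ is close to $2^{(-1)^k}$. The measure $\mu=|d\arg x|/2\pi$ gives each $\Gamma_k$ mass 1. If $h$ is harmonic near the closed disc bounded by $\Gamma_k$, the residue theorem gives
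$$\int_{\Gamma_k}h\,d\mu=(-1)^k\sum_{z\text{ inside }\Gamma_k}\operatorname{ord}_z(x)\,h(z).\tag{6}$$

Choose $E\in\mathbb Q[t]$ that equals 1 at the zeros of $x$, vanishes at its finite poles, and has no zero on the compact set $\{|x|\le1\}$. To construct it, let $E_0=\prod(t-z)^2$, the product being over the finite poles. Choose a real polynomial $\ell$ with $e^{\ell}=1/E_0$ at the zeros of $x$. Approximate $e^\ell$ on $\{|x|\le1\}$ by a polynomial over $\mathbb Q$ with the same values at those zeros, and multiply by $E_0$.

Choose a sign, and write $x(2t)^{\pm1}=y_1/y_2$ with coprime $y_1,y_2\in\mathbb Z[t]$. For a suitable integer $D_0\ge1$,
$$Q=D_0\prod_{x(t)=T_1}\Bigl(y_1(t)\bigl(\theta+(q-\theta)E(t)\bigr)-T_2\,\theta\,y_2(t)\Bigr)$$
is a polynomial over $\mathbb Z$ in $T_1,T_2,\theta,q$. Its Mahler measure in $T_1,T_2$ is
$$m(Q)=\log D_0+\int_\Gamma\log\max\bigl(|y_1|\,|\theta+(q-\theta)E|,\ |\theta y_2|\bigr)\,d\mu.$$
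Let $m_1$ and $m_0$ be its values at $(\theta,q)=(1,1)$ and $(0,1)$. Both are logarithms of positive rational numbers. Indeed, $\int_{\Gamma_k}\log|y_j|\,d\mu$ is the integral of $\eta(x,y_j)/2\pi$ over a closed curve, and all the tame symbols are rational.

Suppose that $q/\theta$ is close to 1. The first entry of the maximum is then the larger one exactly for even $k$ (sign $+$) or exactly for odd $k$ (sign $-$). Apply (6) to $h=\log|1+(q/\theta-1)E|$. This function equals $\log(q/\theta)$ at the zeros of $x$ and vanishes at its finite poles. The curve $\Gamma_k$ encloses $1+2\lfloor k/2\rfloor$ zeros, counted with multiplicity. So the even curves contribute $(n+1)^2\log(q/\theta)$ in total, and the odd curves contribute $-n^2\log(q/\theta)$. Adding $m_1+(2n+1)\log\theta$, we obtain
$$m(Q)=m_1+(2n+1)\log q+\nu\log(q/\theta),$$
with $\nu=n^2$ or $\nu=-(n+1)^2$ according to the sign.

Suppose instead that $\theta/q$ is a small complex number. The first entry is then the larger one on all of $\Gamma$. The function $E+(\theta/q)(1-E)$ has no zero on $\{|x|\le1\}$ and equals 1 at the zeros of $x$. Jensen's formula, applied to its product over the fibres of $x$, gives
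$$m(Q)=m_0+(2n+1)\log q .$$

Now multiply $Q$ over the conjugates of $\theta$, obtaining a polynomial in $\mathbb Z[T_1,T_2]$. Choose $D_n\ge 2$ divisible by the numerators of $e^{m_0}$ and $e^{m_1}$ for both signs. Multiplying our polynomial by a suitable positive integer gives (5). $\square$

**Proposition 3.2.** *The number $\log D_1$ dominates every element of $\Lambda$. Every $\mathbb Q$-linear map $\varphi:\Lambda\to\mathbb R$ that is nonnegative on $\mathcal M\cap\Lambda$ is multiplication by some $\lambda\ge0$.*

*Proof.* A *Perron number* is a real algebraic integer $\theta>1$ whose other conjugates have smaller modulus. The logarithms of Perron numbers span $\Lambda$. Indeed, let $\alpha>0$ be algebraic, let $\varpi$ be a Pisot number generating $\mathbb Q(\alpha)$, and let $a\ge 1$ be an integer with $a\alpha$ integral. Then $a\alpha\varpi^k$ and $a\varpi^k$ are Perron for large $k$.

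Let $\theta$ be a Perron number of degree $d$, and put $b=D_1$. By Dirichlet's theorem there are integers $k,l\to\infty$ with $\theta^k/b^l\to1$. For fixed $n$ and large $k,l$ in this sequence, Lemma 3.1 gives
$$d\log D_n+(2n+1)d\,l\log b+\nu\,(l\log b-k\log\theta)\in\mathcal M .$$
Taking $n=1$ and both values of $\nu$ shows that $\log b$ dominates $\log\theta$.

Next apply $\varphi$, divide by $l$, and pass to the limit:
$$(2n+1)d\,\varphi(\log b)+\nu\Bigl(\varphi(\log b)-\frac{\log b}{\log\theta}\varphi(\log\theta)\Bigr)\ge0 .$$
Let $n\to\infty$ for both values of $\nu$. The expression in parentheses must vanish. Hence $\varphi$ is multiplication by $\lambda=\varphi(\log b)/\log b\ge0$. $\square$

## 4. Pairs of functions with a prescribed integration path

In §§4–5 we fix a marked curve and an arc system $\gamma$, and write $\langle\ ,\ \rangle=\langle\ ,\ \rangle_\gamma$. Fix a Riemannian metric on $\mathcal X$, and let $\delta(t)$ be the distance from $t$ to $S$. A *disc set* is a finite, possibly empty, union of disjoint smoothly bounded closed discs in $\mathcal X\setminus S$.

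### Upper bounds

Let $x,y\in k(X)^\times$ with $x$ nonconstant. Let $P_{x,y}\in\mathbb Z[i][T_1,T_2]$ be the characteristic polynomial of $y$ for the extension $k(X)/K(x)$, scaled to be primitive over $\mathbb Z[i][T_1]$. Put $m(x,y)=m(P_{x,y})\in\mathcal M$. Formula (2) applies to it on $\mathcal X$.

For $a\in K$, let $H(a)$ be the least value of $\max(|n|,n')$ over all ways of writing $a=n/n'$ with $n\in\mathbb Z[i]$ and $n'\in\mathbb Z_{>0}$. Put $w(a)=1+\log H(a)$.

**Lemma 4.1.** *(a) If all the functions and both products are nonconstant, then*
$$m\Bigl(\prod x_i^{a_i},\prod y_j^{b_j}\Bigr)\le\sum_{i,j}|a_i||b_j|\,m(x_i,y_j)\qquad(a_i,b_j\in\mathbb Z).$$
*(b) For fixed nonconstant $x,s,s'$ and all $a,b\in K^\times$,*
$$m(x,1-as)=m(1-as,x)\le Cw(a),\qquad m(1-as,1-bs')\le Cw(a)w(b).$$

*Proof.* If $x,y$ are both nonconstant, $P_{x,y}$ is, up to a unit, the $[k(X):K(x,y)]$-th power of their irreducible equation. So $m(x,y)=m(y,x)$. Clearly $m(x,1/y)=m(x,y)$. For (a), it remains to prove that $m(x,yy')\le m(x,y)+m(x,y')$.

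By Gauss's lemma, the valuation of $P^*_{x,y}$ at a prime of $\mathbb Z[i][T_1]$ is $\sum_j\max(0,-v(y^{(j)}))$. Here $v$ extends that valuation, and the $y^{(j)}$ are the conjugates of $y$ over $K(x)$, with multiplicity. Hence $P^*_{x,yy'}$ divides $P^*_{x,y}P^*_{x,y'}$. The quotient has nonnegative measure, and $\log^+|yy'|\le\log^+|y|+\log^+|y'|$. Now use (2).

For (b), make the corresponding affine substitutions in $P_{x,s}$ or $P_{s,s'}$ and clear denominators. The measure is at most the logarithm of the sum of the absolute values of the coefficients. $\square$

### $N$-pairs

For $x,y\in U_1$, put $L(x,y)=(\log|x|,\log|y|)$, allowing infinite values. Call $(x,y)$ an *$N$-pair* if $L(x,y)$ vanishes only on $S$, and $\Delta(x,y)$ has class $N\gamma$ in $H_1(\mathcal X,S)$. Such $x,y$ are necessarily nonconstant. By (2),
$$m(x,y)\equiv N\langle x,y\rangle\pmod\Lambda\qquad\text{for every $N$-pair.}\tag{7}$$

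**Lemma 4.2.** *Let $(x,y)$ be an $N$-pair and $A$ a disc set. Let $x',y'\in U_1$ be such that $L(x',y')$ vanishes only on $S$. Suppose that $L(x,y)$ and $L(x',y')$ are homotopic as maps to $\mathbb R^2\setminus\{0\}$ outside the union of $A$, $S$ and a finite set. Then $(x',y')$ is an $N$-pair.*

*Proof.* The intersection number of $\Delta(x,y)$ with a generic loop counts the signed crossings of $L(x,y)$ through the positive vertical axis. Up to a universal sign, it is the winding number of $L(x,y)$ along the loop. The intersection pairing between $H_1(\mathcal X,S)$ and $H_1(\mathcal X\setminus S)$ is perfect. The latter group is generated by loops avoiding $A$ and any given finite set. $\square$

In particular, if $(x,y)$ is an $N$-pair, so is $(xy^l,y)$ for every $l\in\mathbb Z$. We also get the following rule, and the same rule with $x$ and $y$ exchanged.

> $(*)$ If $(x,y)$ is an $N$-pair, $g\in U_1$, $k\ge1$, and $\bigl|\log|g|\bigr|<k\bigl|\log|y|\bigr|$ on $\{|x|=1\}\setminus S$, then $(x,y^kg^{\pm1})$ are $N$-pairs.

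**Lemma 4.3.** *Let $Y\subset\mathcal X$ be compact, with $S$ in its interior. Suppose that $\mathcal X\setminus Y$ has finitely many components and meets every component of $\mathcal X$. Let $\phi$ be continuous on $Y$ and holomorphic in its interior, with $\phi-1$ vanishing to order at least $N$ on $S$. Then $\phi$ is a uniform limit on $Y$ of elements of $U_N$.*

*Proof.* By the Bishop–Mergelyan theorem ([Bi]; see [FFW, §2]), $\phi$ is a uniform limit of meromorphic functions $\psi$ on $\mathcal X$ without poles on $Y$. Their jets at $S$ converge to those of $\phi$. By Riemann–Roch, meromorphic functions without poles on $Y$ realize all finite jets at $S$. After a small correction, we may therefore assume that $\psi-1$ vanishes to order at least $N$ on $S$.

On each component, every divisor class of large degree contains an effective divisor supported outside $Y$. Indeed, effective divisors outside $Y$ of degree equal to the genus fill a set with nonempty interior in the Picard variety. In a compact connected group, sufficiently many summands from a nonempty open set give every element.

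Hence, for large $n$, we can write $\psi-1=s_1/s_2$, where $s_2$ is a section of $\mathcal O(np)$ over $\mathcal X$ without zeros on $Y$, and $s_1$ is a section of $\mathcal O(np-Np-Nq)$. For every line bundle $\mathcal L$ on $X$ we have $H^0(\mathcal X,\mathcal L)=H^0(X,\mathcal L)\otimes_K\mathbb C$. Since $K$ is dense in $\mathbb C$, we can approximate $s_1$ and $s_2$ by sections over $X$. $\square$

**Proposition 4.4.** *For every disc set $A$ and every $N\ge1$ there is an $N$-pair $(x,y)$ such that $|x-2|,|y-2|<1/4$ on $A$, and $|L(x,y)|\ge\kappa\delta^N$ on $\mathcal X$.*

*Proof.* Move $\gamma$ off $A$ by an isotopy fixing $S$. In each component draw $2N$ arcs $\sigma_1,\dots,\sigma_{2N}$ parallel to $\gamma$. They have the same endpoints as $\gamma$, are otherwise disjoint, avoid $A$, and are numbered cyclically.

Let $O$ be a union of small closed coordinate discs centred at the points of $S$, with coordinate $t$. Arrange that in each disc the arcs are the $2N$ rays on which $t^N$ is real, with $(-1)^kt^N\ge0$ on $\sigma_k$. Let $R_k$ be the complementary region between $\sigma_k$ and $\sigma_{k+1}$. It contains one sector at each endpoint.

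*Construction of $x$.* Define $\phi=\exp(t^N)$ on $O$ and $\phi=2$ on $A$. Extend $\phi$ continuously along the arcs so that $(-1)^k\log\phi>0$ on $\sigma_k\setminus S$. Let $x\in U_N$ be a close approximation given by Lemma 4.3.

By the maximum principle, $|x-\phi|\le\epsilon|t|^N$ on $O$, where $\epsilon$ is as small as we wish. Thus $(-1)^k\log|x|>0$ on $\sigma_k\setminus S$. The level set $\Gamma=\{|x|=1\}$ avoids $A$, and $\Gamma\setminus S$ is the disjoint union of the pieces $\Gamma_k=\Gamma\cap R_k$.

The boundary of $R_k\cap\{|x|<1\}$ consists of $\Gamma_k$ and whichever of $\sigma_k,\sigma_{k+1}$ has odd index. So, on each component, the classes of the $\Gamma_k$ alternate between $+\gamma$ and $-\gamma$. Call the pieces *positive* or *negative* accordingly. Each component has $N$ positive pieces.

*Construction of $y$.* On $\Gamma\cap O$ we have $|\operatorname{Im}t^N|\ge|t|^N/2$, and the sign of $\operatorname{Im}t^N$ alternates between adjacent sectors. On each disc of $O$ put $\psi=\exp(\pm it^N)$, choosing the sign so that $\log|\psi|$ is positive on the positive pieces and negative on the negative ones.

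By Tietze's theorem, extend $\log\psi$ continuously to $\Gamma$, preserving these signs. Put $\psi=2$ on $A$. Let $y\in U_N$ closely approximate $\psi$ on $O\cup\Gamma\cup A$.

As before, the error on $O$ is at most $\epsilon|t|^N$. So $\log|y|$ has the same sign as $\log|\psi|$ on $\Gamma\setminus S$, and $(x,y)$ is an $N$-pair. On $O$ we have
$$L(x,y)=(\operatorname{Re}t^N,\mp\operatorname{Im}t^N)+O(\epsilon|t|^N).$$
Together with compactness, this gives the lower bound. $\square$

**Lemma 4.5.** *Some positive $e_\gamma\in\mathcal M\cap W_\gamma$ dominates every element of $W_\gamma$.*

*Proof.* Call a 1-pair *transverse* if $|L(x,y)|\ge\kappa\delta$ near $S$. Take a transverse 1-pair $(x_0,y_0)$ from Proposition 4.4, and put $e_\gamma=m(x_0,y_0)+\log D_1$. Let $\mathcal B$ be the space of numbers dominated by $e_\gamma$. By Proposition 3.2 and (7), it contains $\Lambda$ and $\langle x_0,y_0\rangle$.

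Let $(x,y)$ be any transverse 1-pair with $\langle x,y\rangle\in\mathcal B$, and let $g\in U_1$. The sets $\{|xy^l|=1\}$, for $l\in\mathbb Z$, meet each other only in $S$. So for all but finitely many $l$, the function $x'=xy^l$ has the property that $\{|x'|=1\}$ contains no zero or pole of $g$.

On that set, $|\log|g||\le C\delta$ and $|\log|y||\ge\kappa\delta$. By $(*)$, the pairs $(x',y^kg^{\pm1})$ are 1-pairs for large $k$, and they are also transverse for large $k$. By (7),
$$k\langle x,y\rangle\pm\langle x',g\rangle\in\mathcal M+\Lambda .$$
Hence $\langle x',g\rangle\in\mathcal B$. Using two values of $l$ gives $\langle y,g\rangle\in\mathcal B$.

The pair $(x',y^kg)$ satisfies the same hypotheses as $(x,y)$. So for every $f\in U_1$, both $\langle y^kg,f\rangle$ and $\langle y,f\rangle$ lie in $\mathcal B$. Therefore $\langle g,f\rangle\in\mathcal B$. $\square$

## 5. Positive functionals

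This section proves the following statement.

**Proposition 5.1.** *Let $\Psi:W_\gamma\to\mathbb R$ be $\mathbb Q$-linear and zero on $\Lambda$. Suppose that for some $\lambda\ge0$ we have $\Psi(\xi)\ge-\lambda\xi$ for all $\xi\in\mathcal M\cap W_\gamma$. Then $\Psi=0$.*

Write $\Psi(f,g)=\Psi(\langle f,g\rangle)$. By (7),
$$N\,\Psi(x,y)\ge-\lambda\,m(x,y)\qquad\text{for every $N$-pair.}\tag{8}$$
Let $s,s'\in k(X)^\times$ vanish to order at least 2 at $p$ and $q$. For $a,b\in K$ put
$$f_a=1-as,\qquad g_b=1-bs',\qquad F=1/s,\qquad G=1/s'.$$
Then $f_a,g_b\in U_2$, $f_0=g_0=1$, and $F=G=\infty$ on $S$.

### A growth estimate

**Lemma 5.2.** *For $a$ in a bounded subset of $K$ and all $b\in K$,*
$$|\Psi(f_a,g_b)|\le C\,w(a)^2\,w(b)\,(1+|b|)^{1/2}.$$

*Proof.* We may assume $a,b\ne0$. By compactness, we may also assume that $a$ is close to a fixed $a_0\in\mathbb C$.

Choose a disc set $A$ whose interior contains $F^{-1}(\{0,a_0\})$. The zeros and poles of $f_a$ then stay in a fixed compact subset of the interior of $A$. Outside $A$ we have $|\log|f_a||\le C\delta$.

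Take $(x,y)$ from Proposition 4.4 with $N=1$, and write $L(x,y)=(u,v)$. Fix a large integer $j$, independent of $a$ and $b$. By $(*)$, the pairs $(x^jf_a^{\pm1},y)$ are 1-pairs. Inequality (8) and Lemma 4.1 give
$$|\Psi(f_a,y)|\le Cw(a).\tag{9}$$

Let $d$ be the degree of $s':\mathcal X\to\mathbb P^1$. For $0\le l\le2d+1$ put
$$z_l=x^jf_ay^l,\qquad\Gamma_l=\{|z_l|=1\}.$$
Each $(z_l,y)$ is a 1-pair. We have
$$|v|\ge\kappa\delta\quad\text{on }\Gamma_l .\tag{10}$$
This is clear on $A$ and where $v$ is infinite. Elsewhere it follows, for large $j$, from $|ju+lv|\le C\delta$ and $|(u,v)|\ge\kappa\delta$.

The maps $z_l$ are Lipschitz for the spherical metric, with constant at most $CH(a)$. Indeed, on $A$ the fixed factor $x^jy^l$ has no zero or pole, and $f_a$ has Lipschitz constant at most $C\max(|a|,|a|^{-1})$. Outside $A$, the functions $f_a^{\pm1}$ and their derivatives are uniformly bounded. Together with (10), this gives
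$$\operatorname{dist}(t,\Gamma_{l'})\ge\kappa\,\delta(t)/H(a)\qquad(t\in\Gamma_l,\ l'\ne l).\tag{11}$$

Put $\rho=\kappa_1(1+|b|)^{-1/2}$ with $\kappa_1$ small. Since $|s'|\le C\delta^2$ near $S$, we have $|bs'|\le1/2$ where $\delta\le\rho$, and
$$\bigl|\log|g_b|\bigr|\le C\delta/\rho\qquad\text{where }\delta\le\rho.\tag{12}$$
Thus the zeros and poles of $g_b$, of which there are at most $2d$, all have $\delta>\rho$.

Put $r=\kappa_2\rho/H(a)$ with $\kappa_2$ small. By (11), each zero or pole of $g_b$ is within distance $r$ of at most one $\Gamma_l$. So for at least two values of $l$, the set $\Gamma_l$ has distance at least $r$ from all of them. Fix such an $l$.

By the local normal form $t\mapsto t^e$ and compactness, $s'$ maps the ball of radius $r$ about any point $t$ onto a set containing the spherical ball of radius $\kappa r^d$ about $s'(t)$. Hence, on $\Gamma_l$, the function $s'$ stays at spherical distance at least $\kappa r^d$ from $1/b$ and $\infty$. It follows that
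$$\bigl|\log|g_b|\bigr|\le Cw(a)w(b)\quad\text{on }\Gamma_l .$$

Combining this with (10) and (12), we find a positive integer $k\le Cw(a)w(b)/\rho$ such that $|\log|g_b||<k|v|$ on $\Gamma_l\setminus S$. By $(*)$, the pairs $(z_l,y^kg_b^{\pm1})$ are 1-pairs. Now (8), (9) and Lemma 4.1 give
$$|\Psi(z_l,g_b)|\le k|\Psi(z_l,y)|+\lambda k\,m(z_l,y)+\lambda\,m(z_l,g_b)\le Cw(a)^2w(b)/\rho .$$
Using both values of $l$ eliminates $y$, and gives the same bound for $\Psi(x^jf_a,g_b)$. Repeating the argument with $j+1$ eliminates $x$. $\square$

### Harmonic functions sampled on $K$

A *charge* is a function $c:K\to\mathbb R$ with bounded support and
$$\|c\|=\sum_a|c(a)|\,w(a)^2<\infty.$$
Write $[a]$ for the unit charge at $a$. Call $c$ *null* if $\sum_ac(a)a^n=0$ for all $n\ge0$. The *potential* of $c$ is $\Phi_c(\zeta)=\sum_ac(a)\log|\zeta-a|$.

By Lemma 5.2,
$$\Psi(c,d)=\sum_{a,b}c(a)d(b)\,\Psi(f_a,g_b)$$
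is a bounded bilinear form on the charges supported in any fixed bounded set.

The next lemma uses É. Borel's growth argument and a duality in the style of Brown, Shields and Zeller [BSZ].

**Lemma 5.3.** *(a) Let $h$ be harmonic on $\mathbb C$, with $|h(a)|\le Cw(a)(1+|a|)^{1/2}$ for all $a\in K$. Then $h$ is constant.*

*(b) Let $a_0\in\mathbb C$. There are arbitrarily small closed discs $B$, each with an open set $\Omega$ such that $a_0\in\Omega\subset B$, and charges $\beta_a$ for $a\in\Omega$, with the following properties:*

- *the $\beta_a$ have bounded norm and are supported in a fixed compact subset of $\operatorname{int}B\setminus\overline\Omega$;*
- *every bounded linear functional of $\beta_a$ is harmonic in $a$;*
- *$[a]-\beta_a$ is null for every $a\in K\cap\Omega$.*

*Proof.* Put $T=\{z\in K:1<|z|<2\}$. We first show that there is an absolute constant $C_0$ such that every real harmonic function $h$ on $\mathbb C$ satisfies
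$$\max_{|z|\le1}|h(z)|\le C_0\sup_{z\in T}\frac{|h(z)|}{w(z)^2}.\tag{13}$$
Normalize so that the supremum is at most 1, and put $M(r)=\max_{|z|\le r}|h|$.

Suppose that $3/2\le r\le7/4$, that $M=M(r)\ge8$, and that $M(r+1/M)\le2M$. Then $|\nabla h|\le CM^2$ on $|z|\le r+1/(2M)$. Take a point of the circle $|z|=r$ where $|h|=M$. Within distance $M^{-2}$ of it there is a point $z\in T$ with $w(z)\le C\log M$. Thus $M\le C+C\log^2M$, so $M\le C_0$ for an absolute constant $C_0\ge8$.

If $M(3/2)>C_0$, define $r_0=3/2$ and $r_{n+1}=r_n+1/M(r_n)$. By induction, $M(r_n)\ge2^nM(r_0)$ and $r_n\le7/4$ for all $n$. This is impossible, and (13) follows.

For (a), apply (13) to $h(Rz)$ for positive integers $R$. This gives $\max_{|z|\le R}|h|=O(R^{1/2}\log R)$, so $h$ is constant by Liouville's theorem.

For (b), note that only finitely many $z\in K$ have $w(z)$ below a given bound. So $h\mapsto h/w^2$ embeds the real harmonic polynomials in the Banach space $c_0(T)$, whose dual is $\ell^1(T)$.

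By (13), the coefficients of $1$, $\operatorname{Re}z^n$ and $\operatorname{Im}z^n$ in $h$ are functionals of norm at most $2C_0$. By Hahn–Banach, they are represented by charges $e_0,e_n,e'_n$ on $T$ of norm at most $2C_0$. For $|a|<1/2$ put
$$\beta_a=e_0+\sum_{n\ge1}\bigl(\operatorname{Re}(a^n)\,e_n+\operatorname{Im}(a^n)\,e'_n\bigr).$$
Then $\sum_z\beta_a(z)h(z)=h(a)$ for every harmonic polynomial $h$. This gives the three properties for $\Omega=\{|z|<1/2\}$ and $B=\{|z|\le3\}$.

Finally, apply an affine map with coefficients in $K$ that shrinks $B$ and moves $\Omega$ over $a_0$. Such a map changes $w$ by a bounded factor. $\square$

### A vanishing lemma

**Lemma 5.4.** *Let $c$ and $d=[b]-\beta$ be null charges. Let $B$ and $B'$ be closed discs whose interiors contain $\overline{\operatorname{supp}c}$ and $\{b\}\cup\overline{\operatorname{supp}\beta}$ respectively. Suppose that:*

1. *$A=F^{-1}(B)\cup G^{-1}(B')$ is a disc set;*
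2. *the compact set $Z=G(F^{-1}(B))\cap B'$ does not meet $\overline{\operatorname{supp}\beta}$, and $\Phi_d\le-1$ on $Z$.*

*Then $\Psi(c,d)=0$.*

*Proof.* Fix $N\ge1$. We first choose finitely supported, rational-valued charges $c_n\to c$ and $d_n=[b]-\beta_n\to d$ whose moments of orders $0,\dots,N$ vanish.

To do this, truncate $c$ and $\beta$ and approximate their values by rationals. The resulting moment errors lie in $\mathbb Q\oplus K^N$ and tend to zero. Every nonempty open set contains $2N+1$ points $a\in K$ whose vectors $(1,a,\dots,a^N)$ form a $\mathbb Q$-basis of $\mathbb Q\oplus K^N$. Rational charges at such points, tending to zero, remove the errors. We can thus keep the supports of the $c_n$ in a fixed compact subset of $\operatorname{int}B$, and those of the $\beta_n$ in a fixed compact subset of $\operatorname{int}B'\setminus Z$.

Let $z_0$ be the centre of $B$. For $\zeta\notin B$ we have
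$$\Phi_{c_n}(\zeta)=-\operatorname{Re}\sum_{j>N}\frac1j\sum_a\bigl(c_n(a)-c(a)\bigr)\Bigl(\frac{a-z_0}{\zeta-z_0}\Bigr)^j ,$$
and similarly for $d_n$. Since $F$ and $G$ have poles on $S$, there are $\epsilon_n\to0$ such that
$$|\Phi_{c_n}\circ F|\le\epsilon_n\delta^N\ \text{ off }F^{-1}(B),\qquad|\Phi_{d_n}\circ G|\le\epsilon_n\delta^N\ \text{ off }G^{-1}(B').\tag{14}$$
Also $\Phi_{d_n}\le-1/2$ on $Z$ for large $n$.

Take the $N$-pair $(x,y)$ given by Proposition 4.4 for $A$, and write $L=L(x,y)=(u,v)$. On $A$ we have $1/2<u,v<1$. For rational $0<\epsilon<1/2$ and signs $\sigma,\sigma'$, put
$$L'=\bigl(\epsilon u+\sigma\,\Phi_{c_n}\circ F,\ \ \epsilon v+\sigma'\,\Phi_{d_n}\circ G\bigr).$$
For $n$ large in terms of $N$ and $\epsilon$, the following hold.

- Outside $A\cup S$, the perturbation $L'-\epsilon L$ is smaller than $\epsilon|L|$, by (14).
- On $A\setminus F^{-1}(B)$, the first coordinate of $L'$ is nonzero.
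- On $A\setminus G^{-1}(B')$, the second coordinate is nonzero.
- On $F^{-1}(B)\cap G^{-1}(B')$, the second coordinate is nonzero, because $G$ takes values in $Z$ there.

Let $M$ be a common denominator of $\epsilon$ and the values of $c_n$ and $d_n$. Put
$$x'=x^{M\epsilon}\prod_af_a^{\,\sigma Mc_n(a)},\qquad y'=y^{M\epsilon}\prod_ag_a^{\,\sigma'Md_n(a)}.$$
Since $c_n$ and $d_n$ have total mass zero, $L(x',y')=ML'$. By Lemma 4.2, $(x',y')$ is an $N$-pair. Lemma 4.1 gives
$$M^{-2}m(x',y')\le C\|c_n\|\|d_n\|+C_N\,\epsilon .$$
Here $C_N$ is independent of $n$ and $\epsilon$. The essential point is that $C$ depends only on $s$ and $s'$, and not on $N$.

Apply (8), and average over the sign choices $(\sigma,\sigma')$ and $(-\sigma,-\sigma')$. The mixed terms cancel, leaving
$$N\bigl(\epsilon^2\Psi(x,y)+\sigma\sigma'\Psi(c_n,d_n)\bigr)\ge-\lambda\bigl(C\|c_n\|\|d_n\|+C_N\epsilon\bigr).$$
Let $n\to\infty$ and then $\epsilon\to0$. Since $\sigma\sigma'$ can have either sign,
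$$N|\Psi(c,d)|\le\lambda C\|c\|\|d\|.$$
This holds for every $N$, so $\Psi(c,d)=0$. $\square$

### Proof of Proposition 5.1

By Lemma 2.1, it suffices to show that $\Psi(f,g)=0$ for $f,g\in U_2\setminus\{1\}$. Take $s=1-f$, so that $f=f_1$.

Say that a function on $K$ is *harmonic near* $z\in\mathbb C$ if, on a neighbourhood of $z$, it is the restriction of a harmonic function. If this holds for every $z$, the function extends harmonically to $\mathbb C$, because $K$ is dense.

**Claim.** *The function $a\mapsto\Psi(f_a,g)$ is harmonic near every $a_0\in\mathbb C$.*

The claim implies the proposition. By Lemma 5.2 with the two pencils exchanged, $|\Psi(f_a,g)|\le Cw(a)(1+|a|)^{1/2}$. By Lemma 5.3(a), the function is constant. It vanishes at $a=0$, hence also at $a=1$.

To prove the claim, put $Q=F^{-1}(a_0)$, a finite subset of $\mathcal X\setminus S$. We may assume that $g$ does not take the value 1 on $Q$. Indeed, choose $s''\in k(X)$ vanishing to order at least 2 at $p,q$ and having no zero or pole on $Q$. For all but finitely many integers $n$, both $1-ns''$ and $g\cdot(1-ns'')$ have the required property, and $g$ is their quotient.

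Take $s'=1-g$. Then $G$ is finite on $Q$. Let $b_1,\dots,b_r$ be its distinct values there.

*Choice of discs.* Apply Lemma 5.3(b) at each $b_i$, obtaining $B'_i$, $\Omega'_i$ and charges $\beta^i_b$. Take the $B'_i$ disjoint, and so small that $B'_i$ contains no critical value of $G$ except possibly $b_i$. Then $G^{-1}(B'_i)$ is a disc set.

The potentials of the $\beta^i_b$ are uniformly bounded on $\Omega'_i$. So there is $\rho>0$ such that each disc $|\zeta-b_i|<2\rho$ lies in $\Omega'_i$, and
$$\log|\zeta-b|-\Phi_{\beta^i_b}(\zeta)\le-1\qquad\text{for }|\zeta-b_i|\le\rho,\ |b-b_i|<2\rho .\tag{15}$$

Next apply Lemma 5.3(b) at $a_0$, obtaining $B$, $\Omega$ and $\beta_a$. Take $B$ so small that $F^{-1}(B)$ is a disc set, and $G$ maps each of its components into one of the discs $|\zeta-b_i|\le\rho$. Fix $a\in K\cap\Omega$, and put $c=[a]-\beta_a$.

*The function $b\mapsto\Psi(c,[b])$ is harmonic near every $b_0\in\mathbb C$.* There are two cases.

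Suppose first that $|b_0-b_i|<2\rho$ for some $i$. Each component of $F^{-1}(B)$ is contained in $G^{-1}(B'_i)$ or disjoint from it. Together with (15), this shows that Lemma 5.4 applies to $d=[b]-\beta^i_b$ for $b\in K$ near $b_0$. Thus $\Psi(c,[b])=\Psi(c,\beta^i_b)$, which is harmonic in $b$.

Otherwise, apply Lemma 5.3(b) at $b_0$. Take the disc $B'$ so small that it misses all the discs $|\zeta-b_i|\le\rho$ and $G^{-1}(B')$ is a disc set. Lemma 5.4 then applies with $Z=\emptyset$, and gives the same conclusion.

By Lemmas 5.2 and 5.3(a), $\Psi(c,[b])$ is constant in $b$. It vanishes at $b=0$, hence also at $b=1$. Therefore
$$\Psi(f_a,g)=\Psi(\beta_a,[1])\qquad(a\in K\cap\Omega).$$
The right side is harmonic on $\Omega$. This proves the claim and the proposition. $\square$

## 6. Proofs of the main results

**Proof of Theorem C.** The inclusion $\mathcal M\subset\mathcal R\cap[0,\infty)$ follows from (3).

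Conversely, let $\xi\in\mathcal R$ be positive, and suppose that $\xi\notin\mathcal M$. By Lemma 2.1, $\xi$ lies in a finite sum $W=W_{\gamma_1}+\dots+W_{\gamma_r}$. By Lemma 4.5, $e=\sum_je_{\gamma_j}$ dominates every element of $W$. Put
$$\mathsf p(z)=\inf\{t\in\mathbb Q: te-z\in\mathcal M\}\qquad(z\in W).$$
This is finite, since the set is nonempty and bounded below by $z/e$. It is subadditive and homogeneous for positive rational scalars. Moreover $\mathsf p(-\xi)\ge0$, since $te+\xi\in\mathcal M$ with $t<0$ would imply $\xi\in\mathcal M$.

The Hahn–Banach theorem holds, with its usual proof, for real-valued functionals on $\mathbb Q$-vector spaces. It gives a $\mathbb Q$-linear map $\varphi:W\to\mathbb R$ with $\varphi\le\mathsf p$ and $\varphi(-\xi)=\mathsf p(-\xi)$. Then
$$\varphi\ge0\text{ on }\mathcal M\cap W,\qquad\varphi(e)=1,\qquad\varphi(\xi)\le0 .$$

By Proposition 3.2, $\varphi$ is multiplication by some $\lambda\ge0$ on $\Lambda$. The map $\Psi(z)=\varphi(z)-\lambda z$ satisfies the hypotheses of Proposition 5.1 on each $W_{\gamma_j}$. Hence $\varphi(z)=\lambda z$ on $W$. Now $\varphi(e)=1$ gives $\lambda>0$, so $\varphi(\xi)>0$. This is a contradiction. $\square$

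If $\xi\in\mathcal M$, then $\xi=\frac an\,m(P)$ with integers $a\ge0$ and $n\ge1$, so $m(P^a)=n\xi$. It therefore remains only to show that the numbers in the other statements lie in $\mathcal R$.

**Proof of Theorem A.** Integrating (1) from $1/2$ to $z$ shows that $D(z)/\pi\in\mathcal R$ for every algebraic $z\ne0,1$. If $\chi$ has conductor $q$, the Gauss sum and the functional equation give the classical identity (see [BM, §1])
$$L'(\chi,-1)=\frac{q^{3/2}}{4\pi}L(\chi,2)=\frac q{4\pi}\sum_{a=1}^{q-1}\chi(a)\,D(e^{2\pi ia/q}).$$
Thus $L'(\chi,-1)$ is a positive element of $\mathcal R$, and Theorem C applies. $\square$

**Proof of Theorem B.** Let $\mathbf f$ have level $N$ and coefficient field $K_{\mathbf f}$. Put $X=X_1(N)$ and
$$\mathbf L=\bigl(L'(\mathbf f^\sigma,0)\bigr)_\sigma\in K_{\mathbf f}\otimes\mathbb R .$$
The Hecke idempotent of $\mathbf f$ cuts out a direct summand $H_{\mathbf f}$ of $H^1(X(\mathbb C),2\pi i\,\mathbb Q)^+$. It is a nonzero $K_{\mathbf f}$-vector space.

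We use Beilinson's theorem [Be, Theorem 1.3] in its Hecke-equivariant form [Br, §4]. It gives a subspace of $H^2_{\mathcal M}(X,\mathbb Q(2))\subset K_2(X)\otimes\mathbb Q$ whose image under the regulator is $\mathbf L\cdot H_{\mathbf f}$.

Choose $0\ne h\in H_{\mathbf f}$ and an element of this subspace with regulator $\mathbf Lh$. Over the function field, this element is a rational combination of symbols. Hence $\mathbf Lh$ is represented by a form $i\sum_jr_j\,\eta(f_j,g_j)$, with $r_j\in\mathbb Q$ and $f_j,g_j\in\mathbb Q(X)^\times$.

By duality there is $\gamma\in H_1(X(\mathbb C),\mathbb Q)$ such that $\int_\gamma\mu h=2\pi i\operatorname{Tr}(\alpha\mu)$ for all $\mu\in K_{\mathbf f}$. Then
$$\sum_\sigma\sigma(\alpha)L'(\mathbf f^\sigma,0)=\operatorname{Tr}(\alpha\mathbf L)=\sum_j\frac{r_j}{2\pi}\int_\gamma\eta(f_j,g_j)\in\mathcal R .$$
Apply Theorem C to the absolute value of this number.

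For an elliptic curve $E/\mathbb Q$, take $\alpha=1$ and the newform given by modularity [BCDT]. Note that $L'(E,0)=\pm NL(E,2)/4\pi^2$ is nonzero. $\square$

**Proof of Corollary D.** Part 1 follows from (3), and part 2 from $\Lambda\subset\mathcal R$. For part 3, the volume is a rational combination of values of $D$ at algebraic numbers [NY], so $\operatorname{vol}(M)/\pi\in\mathcal R$. In each case Theorem C applies. $\square$
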